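\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,tikz}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\rr}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\calC}{\mathcal C}
\newcommand{\calK}{\mathcal K}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\calU}{\mathcal U}
\newcommand{\calV}{\mathcal V}
\newcommand{\bv}{\mathbf v}
\newcommand{\bfe}{\mathbf e}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Singularities of infinite type]{Singularities of infinite type in limits
of the vector-valued Allen-Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the limit interface of bounded energy solutions to the planar
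vector-valued Allen-Cahn equation can have infinitely many junctions
accumulating at an interior point. This answers a question left open by
Bethuel. The proof colors a network that has infinitely many regions with four
wells, and realizes it by weakly coupled transition layers.

Moreover, the potential can be taken arbitrarily close in $C^\infty$ to a sum of
scalar double wells, for which no such singularity exists.
\end{abstract}

\maketitle

\section{Introduction}

Planar networks arise as interfaces of the vector-valued Allen-Cahn equation,
and this relation has been examined from many sides (see for instance
\cite{BR}, \cite{BGS}, \cite{Sa} and \cite{Be}). We consider the stationary
equation
\begin{equation}\label{ac}
-\Delta u_\eps+\frac{\nabla W(u_\eps)}{\eps^2}=0,\qquad
u_\eps:\Omega\subset\rr^2\to\rr^d,
\end{equation}
and sequences of solutions with $\eps\to0$ and bounded energy:
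\begin{equation}\label{bound}
\sup_\eps\int_\Omega\Big(\frac\eps2|\nabla u_\eps|^2+\frac{W(u_\eps)}{\eps}\Big)<\infty .
\end{equation}
As in \cite{Be}, a smooth function $W\ge0$ is a \emph{multi-well potential} if
it has finitely many zeros (the wells) and at least two, its Hessian is positive
definite at each of them, and for some $\alpha>0$ we have
$u\cdot\nabla W(u)\ge\alpha|u|^2$ when $|u|$ is large.

Bethuel \cite{Be} proved the following for every multi-well potential. Along a
subsequence, the integrands in \eqref{bound} converge to a measure whose support
$\calS$, the \emph{limit interface}, is rectifiable and has finite length. Away
from $\calS$ the solutions converge locally uniformly to wells. Weighted by the
limit of $W(u_\eps)/\eps$, the set $\calS$ is a stationary varifold, and near
almost all of its points it is a segment. The remaining points are divided into
two classes.

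\begin{definition}
A point of $\calS$ is of \emph{finite type} if, in some disc centered at it,
$\calS$ is a union of finitely many radii. Otherwise it is a \emph{singularity
of infinite type}.
\end{definition}

Allard and Almgren \cite{AA} constructed a stationary varifold with density
bounded below that has a singularity of infinite type. They also proved that
this is impossible when the densities form a discrete set. (For integer
densities, see \cite{Bo} for a quantitative result.) By the integrality theorem
of Hutchinson and Tonegawa \cite{HT}, the scalar Allen-Cahn equation therefore
produces only points of finite type. For systems, Bethuel observed that the set
of possible densities can be infinite, and he left open whether singularities of
infinite type occur \cite[Section 1]{Be}. His theorem has since been extended up
to the boundary \cite{D1} and to the parabolic equation \cite{D2}, but to our
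knowledge this question has remained unanswered.

Our main result is that they do occur.

\begin{teo}\label{main}
There are a multi-well potential $W\in C^\infty(\rr^4)$ and a sequence of
solutions of \eqref{ac}--\eqref{bound} in the unit disc whose limit interface
has a singularity of infinite type at the origin.
\end{teo}

We can also describe the interface and the potential.

\begin{definition}\label{collapsing}
Let $f_-\le f_0\le f_+$ be Lipschitz functions on $[0,1]$ that vanish at $0$.
The union of their graphs is a \emph{collapsing network} if there is a sequence
$1=X_K>X_{K+1}>\dots\to0$ such that, in $(0,1]$, we have $f_0=f_-$ exactly at
the $X_k$ with $k$ even, and $f_0=f_+$ exactly at the $X_k$ with $k$ odd.
\end{definition}

\begin{figure}[ht]
\begin{tikzpicture}[scale=0.9]
\draw (0,0)--(0.9,0.05)--(2.2,0.22)--(5.2,0.95)--(8,2);
\draw (0,0)--(0.6,-0.025)--(1.4,-0.1)--(3.4,-0.46)--(8,-2);
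\draw[very thick] (0.6,-0.025)--(0.9,0.05)--(1.4,-0.1)--(2.2,0.22)
 --(3.4,-0.46)--(5.2,0.95)--(8,-2);
\fill (0,0) circle (1.3pt) node[left]{$0$};
\node at (2.8,-1.2){$c_1$}; \node at (5.4,-0.3){$c_2$};
\node at (3.5,0.15){$c_3$}; \node at (7.2,0.5){$c_3$};
\node at (2.8,1.2){$c_4$};
\end{tikzpicture}
\caption{A collapsing network and its coloring (not to scale).}\label{fig}
\end{figure}

Put $F(s)=\frac14(1-s^2)^2$ and $W_0(u)=\sum_{i=1}^4F(u_i)$.

\begin{teo}\label{main2}
For every $\ell\in\mathbb N$ and $\theta>0$ there is a multi-well potential
$W=W_0+P$, with $\|P\|_{C^\ell(\rr^4)}\le\theta$ and $P=0$ near the wells
$\{\pm1\}^4$, that has the following property. There are $\eps_N\to0$ and
solutions $u_{\eps_N}$ of \eqref{ac} in $\rr^2$, satisfying \eqref{bound} on
every bounded set, whose limit interface agrees in $[0,1]\times\rr$ with a
collapsing network. In this strip the solutions converge to four wells, which
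color the regions of the network.
\end{teo}

For $W_0$ itself the system decouples, and by \cite{HT} and \cite{AA} every
point of every limit interface is of finite type. Thus this property of a
potential is not stable under smooth perturbations.

Like S\'aez Trumper \cite{Sa}, we describe a network
by a coloring of its regions with the wells of $W$, and realize it by
Allen-Cahn solutions that carry a one-dimensional profile along each arc. A fixed
number of colors is enough for arbitrarily many regions, so one potential can
serve for an infinite network. The junctions, however, cannot be modeled on one
fixed solution as they are in \cite{Sa}, because their angles must tend to zero.
We read the horizontal variable as time, so that almost horizontal arcs become
particles on a line and junctions become collisions. Followed towards the origin,
Figure \ref{fig} then shows the \emph{inelastic collapse} of three particles,
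known from granular media \cite{MY}. Since energy is conserved, what the
collisions lose must be stored somewhere. We store it in the middle arc, which
consists of two transition layers whose distance has infinitely many equilibrium
values.

The passage from \eqref{ac} to a particle system is in the spirit of the spatial
dynamics of Kirchg\"assner \cite{Ki} and Mielke \cite{Mi}, and of the Toda system
in \cite{DKPW}. We need errors that are small relative to each of infinitely many
scales, so we prove the required version in full.

The paper has three more sections. In Section \ref{color} we color the network
and construct a stable model for one collision. In Section \ref{approx} we show
that the particle system is approximated by exact solutions of the Allen-Cahn
equation. In Section \ref{proof} we combine these results and prove Theorems
\ref{main} and \ref{main2}.

\begin{rem}
The letter $C$ stands for a constant whose value may change at each occurrence.
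\end{rem}

\section{Collapsing networks and coloring}\label{color}

Consider the four wells
\begin{align*}
c_1&=(-1,-1,-1,-1), & c_2&=(1,-1,-1,-1),\\
c_3&=(1,1,1,-1), & c_4&=(1,1,1,1).
\end{align*}

\begin{prop}\label{coloring}
Let $\calS$ be a closed set that agrees with a collapsing network in
$[0,1]\times\rr$. Then the origin is a singularity of infinite type.
If $(f_1,f_2,f_3,f_4)=(f_-,f_0,f_0,f_+)$, then the map
\begin{equation}\label{sign}
(X,Y)\mapsto\big(\sign(Y-f_i(X))\big)_{i=1}^4
\end{equation}
colors the regions in the strip with $c_1,\dots,c_4$, and regions that share an
arc receive different colors.
\end{prop}

\begin{proof}
For even $k\ge K$, the set $\{X_{k+2}<X<X_k,\ f_-(X)<Y<f_0(X)\}$ is a connected
component of the complement of $\calS$. These components shrink to the origin,
whereas finitely many radii of a disc enclose no region compactly contained in
it. The map \eqref{sign} takes the values $c_1,\dots,c_4$ in order as $Y$
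increases, and it changes across each arc.
\end{proof}

We use four layers, one for each component of $u$, at
heights $q=(q_1,\dots,q_4)$. The layers $2$ and $3$ travel together and form the
middle arc. We introduce the unit vectors
\[
\bfe_0=\tfrac1{\sqrt2}(0,-1,1,0),\quad
\bfe_-=\sqrt{\tfrac23}\,(-1,\tfrac12,\tfrac12,0),\quad
\bfe_+=\sqrt{\tfrac23}\,(0,-\tfrac12,-\tfrac12,1),
\]
and put $z=\bfe_0\cdot q$ and $\rho_\pm=\bfe_\pm\cdot q$. Thus $z$ measures the
width of the middle arc, and $\rho_\pm$ measure its gaps to the outer arcs. Note
that $\bfe_0\perp\bfe_\pm$. The isometry $R(q)=-(q_4,q_3,q_2,q_1)$ fixes $\bfe_0$
and exchanges $\bfe_-$ with $\bfe_+$. For a velocity vector, $\bv$ will always
denote its projection onto $\bfe_0^\perp$.

The slopes of the arcs between $X_k$ and $X_{k-1}$ will be close to
$5^{-k}R^k\bv_*$, where $\bv_*=(-5,2,2,1)$. One computes
\begin{equation}\label{kin}
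\begin{gathered}
\bfe_+\cdot\bv_*=-\sqrt{2/3},\qquad \bfe_-\cdot\bv_*=7\sqrt{2/3},\qquad
\bfe_+\cdot 5R\bv_*=35\sqrt{2/3},\\
5R\bv_*-\bv_*=(0,-12,-12,24)\in\rr\,\bfe_+ .
\end{gathered}
\end{equation}
So a collision of the middle arc with the upper one can turn $\bv_*$ into
$5R\bv_*$, provided that it raises the kinetic energy from $17$ to $25\cdot17$.
To supply this energy we fix a smooth function $\calU:\rr\to\rr$ with
\begin{equation}\label{U}
\calU(s+1)=\tfrac1{25}\,\calU(s),\qquad
\calU(s)=17-\tfrac12s^2\quad\text{for }|s|\le\tfrac14 .
\end{equation}
The next lemma gives such a collision, and shows that it contracts errors. For
$Q\in\rr^4$ we write $\rho=\bfe_+\cdot Q$ and $\zeta=-\bfe_0\cdot Q$.

\begin{lem}\label{collision}
There are a smooth function $\calC(\rho,\zeta)$ with compact support in
$[-1,1]\times(-\frac54,\frac14)$, and constants $A\ge1$, $0<\tau\le\frac1{100}$
and $t_*$, with the following property. Let $\calV=\calU(\zeta)+\calC(\rho,\zeta)$,
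and let $Q(t)$ solve $Q''=\nabla\calV(Q)$. Assume that at $t=0$ we have $\rho=3$
and
\[
D_{\rm in}:=A|\bv-\bv_*|+\big(\zeta^2+\zeta'^2\big)^{1/2}\le2\tau .
\]
Then $Q$ returns transversally to $\{\rho=3\}$ at a time at most $t_*$, it stays
in $\{-\frac98<\zeta<\frac18\}$ until then, and at that time
\[
D_{\rm out}:=A\big|\tfrac15\bv-R\bv_*\big|
+\big((\zeta+1)^2+\tfrac1{25}\zeta'^2\big)^{1/2}\le\tfrac12D_{\rm in}.
\]
\end{lem}

\begin{proof}
The components of $Q'$ orthogonal to $\bfe_+$ and $\bfe_0$ are constant, so we
work in the $(\rho,\zeta)$ plane. Let $\Gamma\subset[0,\infty)\times[-1,0]$ be a
smooth embedded U-shaped curve whose part in $\{\rho\ge\frac12\}$ consists of two
half-lines. It comes in along $\zeta=0$ and goes out along $\zeta=-1$.
Parametrize it by time $t$, with a smooth speed $\nu>0$ that equals $\sqrt{2/3}$
on the first half-line and $35\sqrt{2/3}$ on the second. Choose a smooth function
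$\beta(t)>0$ that equals $1$ on the first half-line and $5^{-1/2}$ on the second,
and put
\[
H=\beta^{-4}-\beta''/\beta .
\]

Let $l$ be arclength, $\kappa$ the curvature and $n$ the signed distance to
$\Gamma$, so that the metric near $\Gamma$ is $(1-\kappa n)^2dl^2+dn^2$. We
regard $\nu$, $\kappa$ and $H$ as functions of $l$, and set $E_*=-50/3$. Near
$\Gamma$ we prescribe
\[
\calV=\tfrac12\nu^2-E_*+\kappa\nu^2n+\tfrac12\big(3\kappa^2\nu^2-H\big)n^2 .
\]
Along the two half-lines this is $17-\frac12n^2$ and $25(17-\frac12n^2)$
respectively, which agrees with $\calU(\zeta)$ by \eqref{U}. Multiplying
$\calV-\calU$ by a cut-off function of $n$, we obtain $\calC$ with the required
support.

The energy $E=\frac12(\rho'^2+\zeta'^2)-\calV$ is conserved, and near $\Gamma$
the equation for $n$ reads
\[
n''=\partial_n\calV-\frac{\kappa}{1-\kappa n}\big(2\calV+2E-n'^2\big).
\]
The right-hand side vanishes for every $l$ when $n=n'=0$ and $E=E_*$. Hence
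$\Gamma$, with the chosen parametrization, is a solution. Moreover, the first
variations $\xi$ of $n$ and $\delta E$ of $E$ along it satisfy
\[
\xi''+H\xi=-2\kappa\,\delta E .
\]
We use the Ermakov-Lewis invariant \cite{Le}. The vector
$Z=(\xi/\beta,\ \beta\xi'-\beta'\xi)$ satisfies
\[
Z_1'=\beta^{-2}Z_2,\qquad Z_2'=-\beta^{-2}Z_1-2\beta\kappa\,\delta E,
\]
so $|Z|$ changes by at most $C|\delta E|$. On the first half-line
$|Z|^2=\xi^2+\xi'^2$, and on the second $|Z|^2=5(\xi^2+\frac1{25}\xi'^2)$.

Solutions close to $\Gamma$ follow it and return transversally to $\{\rho=3\}$,
and their final data depend smoothly on their initial data. Let $J_{\rm in}$ and
$J_{\rm out}$ be the square roots in $D_{\rm in}$ and $D_{\rm out}$, and put
$\gamma=|\bv_{\rm in}-\bv_*|$. Since $|E-E_*|\le C(\gamma+J_{\rm in}^2)$, we have
shown that
\[
J_{\rm out}\le5^{-1/2}J_{\rm in}+C_0\gamma+C(\gamma+J_{\rm in})^2 .
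\]
Conservation of energy gives
\[
\tfrac12\rho_{\rm out}'^{\,2}+\tfrac{25}2J_{\rm out}^2-425
=\tfrac12\rho_{\rm in}'^{\,2}+\tfrac12J_{\rm in}^2-17 .
\]
To first order, the variation of $\rho'_{\rm out}$ is therefore $-\frac1{35}$
times that of $\rho'_{\rm in}$. The other components of $\bv$ do not change, so
\eqref{kin} yields
\[
|\bv_{\rm out}-5R\bv_*|\le\gamma+C(\gamma+J_{\rm in})^2 .
\]
Take $A=\max\{1,5C_0\}$. Since $\frac25<5^{-1/2}$, we get
$D_{\rm out}\le5^{-1/2}D_{\rm in}+CD_{\rm in}^2$. It remains to choose $\tau$
small.
\end{proof}

\section{Approximation scheme}\label{approx}

In this section $\eps=1$, points of the plane are written $(x,y)$, and a dot
denotes $d/dx$. Let $g(\eta)=\tanh(\eta/\sqrt2)$, so that $g''=F'(g)$, and put
\[
\sigma=\int_\rr g'^2,\qquad U_q(y)=\big(g(y-q_i)\big)_{i=1}^4 .
\]

We consider interactions $V:\rr^4\to\rr$ of the form
\begin{equation}\label{V}
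V(q)=V_0(z)+V_-(\rho_-,z)+V_+(\rho_+,z),
\end{equation}
where $V_0\in C_c^\infty((-\frac12,\frac12))$ and
$V_\pm\in C^\infty_c((-\frac12,\frac12)^2)$. We also regard $V_0$ and $V_\pm$ as
functions of $q$. They depend only on the differences $q_i-q_j$.

Fix $\chi\in C_c^\infty((-1,1))$ with $\int\chi=\sigma$. We define
$P=P_0+P_-+P_+$ by
\begin{equation}\label{P}
P_j(u)=\chi\big(g^{-1}(u_2)\big)\,V_j\big(-g^{-1}(u_1),\dots,-g^{-1}(u_4)\big).
\end{equation}
The function $P_0$ involves only $u_2,u_3$, the function $P_-$ only
$u_1,u_2,u_3$, and $P_+$ only $u_2,u_3,u_4$. On the support of $P_j$, the
variables involved satisfy $|g^{-1}(u_i)|\le2$. Extending by zero in these
variables, we obtain smooth functions on $\rr^4$, and
\begin{equation}\label{Pnorm}
\|P\|_{C^\ell}\le C_\ell\sum_j\|V_j\|_{C^\ell}.
\end{equation}
Since $P=0$ where $|u_2|\ge g(1)$, the function $W=W_0+P$ is a multi-well
potential with wells $\{\pm1\}^4$ as soon as the $V_j$ are small. From
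$P(U_q(y))=\chi(y-q_2)V(q)$ and \eqref{P} we obtain
\begin{equation}\label{proj}
\int_\rr P(U_q)\,dy=\sigma V(q),\qquad
\|\nabla P(U_q)\|_{L^2(\rr)}\le C\big(|V(q)|+|\nabla V(q)|\big).
\end{equation}

We look for solutions of the form
\begin{equation}\label{ansatz}
u_i(x,y)=g\big(y-q_i(x)\big)+w_i\big(x,\,y-q_i(x)\big).
\end{equation}
Write $S_x=(x-1,x+1)\times\rr$. The Sobolev and trace inequalities give
\begin{equation}\label{trace}
\|w\|_{L^\infty(S_x)}+\|w(x',\cdot)\|_{H^1(\rr)}+\|w_x(x',\cdot)\|_{L^2(\rr)}
\le C\|w\|_{H^2(S_x)}
\end{equation}
for $|x'-x|\le1$.

\begin{teo}\label{reduction}
There are absolute constants $\mu_0>0$, $C$ and $C_1$ such that the following
holds. Let $V$ be as in \eqref{V}, let $b\in C^2(\rr^4)$ satisfy
$b\ge|V|+|\nabla V|$, and let $q^0,p^0\in\rr^4$ with $p^0\ne0$. Assume that
$|p^0|^2$ and the $C^2$ norms of $V_0$, $V_\pm$ and $b$ are at most
$\mu\le\mu_0$.

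Then $\Delta u=\nabla W(u)$ has a smooth solution in $\rr^2$ of the form
\eqref{ansatz}, with $q\in H^2_{\rm loc}$, $q(0)=q^0$ and $\dot q(0)=p^0$. With
\[
m(x)=b(q(x))+b(q^0)+|p^0|^2,
\]
it has these properties.
\begin{enumerate}
\item[(a)] $|\dot q(x)|^2+\|w\|_{H^2(S_x)}\le Cm(x)$ for every $x$.
\item[(b)] $\int_{x-1}^{x+1}|\ddot q-\nabla V(q)|\le C\sqrt\mu\;m(x)$ for every
$x$.
\item[(c)] Let $I$ be an interval on which the distance from $q(x)$ to
$\spt V_-\cup\spt V_+$ exceeds $C_1m(x)$, and let $\bar m=\sup_Im$. Then the
oscillation of $\bv$ on $I$ is at most $C\bar m^{3/2}$, and that of
$\frac12\dot z^2-V_0(z)$ is at most $C\bar m^2$.
\end{enumerate}
\end{teo}

It is essential that (a) and (b) involve only the local size of $V$, and that (c)
does not involve the length of $I$.

The proof needs a linear estimate. For a bounded function $\varphi\ge0$ on $\rr$
define
\[
\varphi^*(x)=\sup_{x'}e^{-|x-x'|/2}\varphi(x').
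\]
This operation is monotone and subadditive, and $\varphi^{**}=\varphi^*$. The
operator $L=-\partial_\eta^2+F''(g)$ on $L^2(\rr)$ has spectrum
$\{0,\frac32\}\cup[2,\infty)$, and its kernel is spanned by $g'$.

\begin{lem}\label{linear}
Assume that $\varphi(x)=\|h\|_{L^2(S_x)}$ is bounded, and define
\begin{align*}
a(x)&=\frac1\sigma\int_\rr h(x,\eta)g'(\eta)\,d\eta,\\
w(x,\cdot)&=\frac12\int_\rr L^{-1/2}e^{-|x-x'|L^{1/2}}
\big(h(x',\cdot)-a(x')g'\big)\,dx' .
\end{align*}
Then $-w_{xx}+Lw+ag'=h$, each $w(x,\cdot)$ is orthogonal to $g'$, and
\[
\|w\|_{H^2(S_x)}+\|a\|_{L^2(x-1,x+1)}\le C\varphi^*(x).
\]
\end{lem}

\begin{proof}
On the orthogonal complement of $g'$ we have $L\ge1$, and the kernel above is the
Green function of $-\partial_x^2+L$. Thus the equation holds, and
\[
\|w(x,\cdot)\|_{L^2}\le\frac12\int_\rr e^{-|x-x'|}\|h(x',\cdot)\|_{L^2}\,dx'
\le C\varphi^*(x).
\]
The bound on $a$ is immediate. The $H^2$ bound follows from the interior estimate
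for $\Delta w=F''(g)w+ag'-h$ on a wider strip.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
Let $\delta>0$ be a small absolute constant, and take $\mu_0=\delta^3$. The
constants $C$ below do not depend on $\delta$.

\smallskip
\emph{Step 1: a truncated problem.}
Put $\eta=y-q_i(x)$, $p=\dot q$ and $a=\ddot q$. Inserting \eqref{ansatz} in
$\Delta u_i=F'(u_i)+\partial_iP(u)$ gives
\begin{equation}\label{system}
-\partial_x^2w_i+Lw_i+a_ig'=\calR_i:=p_i^2g''-\partial_iP(U_q)+\calR_i',
\end{equation}
where
\[
\calR_i'=p_i^2\partial_\eta^2w_i-2p_i\partial_x\partial_\eta w_i
-a_i\partial_\eta w_i-3gw_i^2-w_i^3-\partial_iP(u)+\partial_iP(U_q).
\]
The terms containing $P$ are evaluated at $y=\eta+q_i(x)$.

For a pair $(w,a)$ let $M(x)=\|w\|_{H^2(S_x)}+\|a\|_{L^2(x-1,x+1)}$, and let
$\calK$ be the set of pairs with $M\le\delta^{3/2}$ on $\rr$. Given
$(w,a)\in\calK$, define $q$ by $\ddot q=a$, $q(0)=q^0$ and $\dot q(0)=p^0$, and
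define $u$ by \eqref{ansatz}. Let $p_i$ be the truncation of $\dot q_i$ to
$[-\delta,\delta]$, and form $\calR$ with this $p$. Put
\[
\omega=\big(|p|^2+b(q)\big)^*\le C\delta^2 .
\]
By \eqref{Pnorm}, \eqref{proj} and \eqref{trace},
\begin{equation}\label{R}
\begin{aligned}
\|\calR'\|_{L^2(S_x)}&\le C\big(\omega(x)^{1/2}+M(x)+\mu\big)M(x),\\
\|\calR\|_{L^2(S_x)}&\le C\omega(x)+C\delta M(x).
\end{aligned}
\end{equation}
Apply Lemma \ref{linear} with $h=\calR_i$ for each $i$. This gives a new pair
$(\tilde w,\tilde a)$ with
\begin{equation}\label{map}
\tilde M\le C\omega+C\delta M^*\le C\delta^2\le\delta^{3/2}.
\end{equation}
We have therefore defined a map from $\calK$ to itself.

Give $\calK$ the topology of weak convergence in $H^2\times L^2$ over every
bounded interval of $x$. Then $\calK$ is convex, compact and metrizable. Along a
convergent sequence, $q$ converges in $C^1_{\rm loc}$, and $w$ converges in
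$H^1_{\rm loc}(\rr^2)$ and locally uniformly. Every product in $\calR$ thus has
at most one factor that converges only weakly, so $\calR$ converges in
distributions. By \eqref{R} it converges weakly in $L^2$ on every strip, with
uniform bounds. The formulas in Lemma \ref{linear} now show that the map is
continuous. The Schauder-Tychonoff theorem gives a fixed point $(w,a)$. From
\eqref{map} we have $M^*\le C\omega+C\delta M^*$, and hence
\begin{equation}\label{Momega}
M\le C\omega .
\end{equation}

\smallskip
\emph{Step 2: the truncation is inactive.}
Let $I_0$ be the largest open interval containing $0$ on which all
$|\dot q_i|<\delta$. On $I_0\times\rr$ the function $u$ is an $H^2_{\rm loc}$
solution of $\Delta u=\nabla W(u)$, so it is smooth there. It satisfies
\begin{align}
\partial_x\big(\tfrac12|u_x|^2-\tfrac12|u_y|^2-W(u)\big)
+\partial_y(u_x\cdot u_y)&=0,\label{cons1}\\
\partial_x(u_x\cdot u_y)
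+\partial_y\big(\tfrac12|u_y|^2-\tfrac12|u_x|^2-W(u)\big)&=0.\label{cons2}
\end{align}
All the quantities in parentheses are integrable on strips. So the integral in
$y$ of the first parenthesis in each line does not depend on $x$.

We have $\partial_yu_i=g'+\partial_\eta w_i$ and
$\partial_xu_i=\partial_xw_i-\dot q_i\,\partial_yu_i$. Recall that
$\partial_xw_i\perp g'$, and that $g$ is a critical point of the one-dimensional
energy, with energy $\sigma$. Using \eqref{proj}, \eqref{trace} and
\eqref{Momega}, we obtain for $x\in I_0$
\begin{equation}\label{expand}
\begin{aligned}
-\int\partial_xu_i\,\partial_yu_i\,dy&=\sigma\dot q_i+O(\omega^{3/2}),\\
\int\Big(\tfrac12|\partial_xu_i|^2-\tfrac12|\partial_yu_i|^2-F(u_i)\Big)dy
&=\sigma\big(\tfrac12\dot q_i^2-1\big)+O(\omega^2),\\
\int P(u)\,dy&=\sigma V(q)+O(\omega^2).
\end{aligned}
\end{equation}
By \eqref{cons1}, the function $\frac12|\dot q|^2-V(q)$ is constant up to an
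error $O(\omega^2)$. Therefore
\begin{equation}\label{speed}
|\dot q(x)|^2\le2m(x)+C\omega(x)^2+C\omega(0)^2\le C\delta^3
\qquad\text{for }x\in I_0 .
\end{equation}
For small $\delta$ this forces $I_0=\rr$. So $u$ is an entire solution and
$p=\dot q$.

\smallskip
\emph{Step 3: localization.}
Let $\tilde m=m+\omega(0)^2$, which is a positive bounded $C^1$ function. By
\eqref{speed} we have $|p|^2+b(q)\le C\tilde m+C\delta^2\omega$, and hence
$\omega\le C\tilde m^*$.

We claim that $\tilde m^*=\tilde m$. Fix $x$, and let $x'$ attain the supremum
that defines $\tilde m^*(x)$. Since
\[
e^{-|x-x'|/2}\tilde m^*(x')\le\tilde m^*(x)=e^{-|x-x'|/2}\tilde m(x'),
\]
we have $\tilde m^*(x')=\tilde m(x')$. Thus
$|\dot q(x')|^2\le\omega(x')\le C\tilde m(x')$. Because $b\ge0$ and
$|D^2b|\le C\mu$, Taylor's formula gives $|\nabla b|^2\le C\mu b$. It follows
that
\[
|\dot{\tilde m}(x')|\le|\nabla b(q(x'))|\,|\dot q(x')|
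\le C\sqrt\mu\;\tilde m(x')<\tfrac12\tilde m(x').
\]
If $x'\ne x$, maximality would give $|\dot{\tilde m}(x')|=\frac12\tilde m(x')$.
So $x'=x$, and the claim is proved.

We now have $\omega\le Cm+C\omega(0)^2$. At $x=0$ this gives
$\omega(0)\le Cm(0)$, and $m(0)\le2m(x)$ for every $x$. Hence
\begin{equation}\label{omega}
\omega\le Cm\le C\mu .
\end{equation}
Together with \eqref{Momega}, this proves (a).

Next, $\int g''g'=0$, and differentiating the identity in \eqref{proj} gives
\[
-\int\partial_iP(U_q)\,g'(y-q_i)\,dy=\sigma\,\partial_iV(q).
\]
So \eqref{system} implies
$\ddot q_i-\partial_iV(q)=\sigma^{-1}\int\calR_i'g'\,d\eta$. Now (b) follows from
\eqref{R}, \eqref{Momega} and \eqref{omega}.

\smallskip
\emph{Step 4: free motion.}
Suppose that $u(x,y)\in\spt P_-$. Then $|g^{-1}(u_i)|\le2$ for $i\le3$, and the
point $\tilde q$ given by $\tilde q_i=y-g^{-1}(u_i(x,y))$ for $i\le3$ and
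$\tilde q_4=q_4(x)$ lies in $\spt V_-$. By (a) and \eqref{trace} we have
$|\tilde q-q(x)|\le C_1m(x)$ for a suitable $C_1$. The same argument applies to
$P_+$.

Under the hypothesis of (c), therefore, $u$ avoids the supports of $P_\pm$ on
$I\times\rr$. There the system splits into three independent systems, for $u_1$,
for $(u_2,u_3)$ and for $u_4$. Each of them satisfies its own version of
\eqref{cons1} and \eqref{cons2}. Put $c=\frac12(q_2+q_3)$. By \eqref{expand} and
\eqref{omega}, the functions $\dot q_1$, $\dot c$ and $\dot q_4$ oscillate by at
most $C\bar m^{3/2}$ on $I$, and
\[
\tfrac12(\dot q_2^2+\dot q_3^2)-V_0(z)=\dot c^2+\tfrac12\dot z^2-V_0(z)
\]
oscillates by at most $C\bar m^2$. Since $\bv=(\dot q_1,\dot c,\dot c,\dot q_4)$
and $|\dot c|\le C\bar m^{1/2}$, this proves (c).
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{main2}}\label{proof}

Theorem \ref{main} follows from Theorem \ref{main2} and Proposition
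\ref{coloring}, so we only need to prove Theorem \ref{main2}. Let $\calC$, $A$,
$\tau$ and $t_*$ be given by Lemma \ref{collision}, and let $K$ be a large
integer. We write $o(1)$ for quantities that tend to zero as $K\to\infty$,
uniformly in the integers $k$ and $N$ below. The constants $C$ do not depend on
$K$, $k$ or $N$.

\smallskip
\emph{Step 1: the potential.}
Write $s=1/z$ for $z>0$. Let $\rho^k$ stand for $\rho_+$ if $k$ is even and for
$\rho_-$ if $k$ is odd. Fix a smooth function $\vartheta:\rr\to[0,1]$ with
$\vartheta=0$ on $(-\infty,-2]$ and $\vartheta=1$ on $[-1,\infty)$. For $z>0$ we
define
\begin{align*}
V(q)&=\vartheta(s-K)\,\calU(s)
+\sum_{k>K}25^{-k}\,\calC\big(k^2\rho^k,\ s-k\big),\\
b(q)&=B\,\vartheta(s-K+1)\,s^2\,25^{-s},
\end{align*}
and for $z\le0$ we put $V=b=0$. The first term of $V$ is $V_0$. The terms with
$k$ even add up to $V_+$, and those with $k$ odd to $V_-$.

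Each derivative with respect to $q$ costs at most a factor $Cs^2$. Hence $V$ has
the form \eqref{V}, the function $b$ is smooth, and the $C^\ell$ norms of $V_0$,
$V_\pm$ and $b$ are $O(K^{2\ell+2}25^{-K})$ for every fixed $\ell$. Moreover
$b\ge|V|+|\nabla V|$ for a suitable constant $B$ independent of $K$. We define
$P$ by \eqref{P}. For large $K$ the potential $W=W_0+P$ has the properties
required in Theorem \ref{main2}.

For $N>K$ we apply Theorem \ref{reduction} with $\mu=CK^625^{-K}$, with
$p^0=5^{-N}R^N\bv_*$, and with $q^0$ determined by
\[
q_2+q_3=0,\qquad z=1/N,\qquad \rho^N=1,\qquad \rho^{N+1}=3(N+1)^{-2}.
\]
We call the resulting solution $u$, omitting the index $N$. Note that $W$ does
not depend on $N$. For $K<k\le N$ we have
\begin{equation}\label{mk}
m(x)\le Ck^2\,25^{-k}\qquad\text{whenever }|s(x)-k|\le2 .
\end{equation}

\smallskip
\emph{Step 2: the sequence of collisions.}
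We measure the deviation from the $k$-th ideal state by
\[
D_k=A\,\big|5^k\bv-R^k\bv_*\big|+J_k,\qquad
J_k=\big((s-k)^2+25^k\dot z^2\big)^{1/2}.
\]
We will find $0=x_N<x_{N-1}<\dots<x_K$ such that
\begin{equation}\label{ind}
D_k(x_k)\le\tfrac23\tau,\qquad \rho^{k+1}(x_k)=3(k+1)^{-2},\qquad
d_k:=\rho^k(x_k)\ge1 .
\end{equation}
This holds for $k=N$. Assume that it holds for some $k>K$.

\emph{Free motion.} Let $I$ be the largest interval starting at $x_k$ on which
$D_k\le\tau$ and $\rho^k\ge3k^{-2}$. By \eqref{kin} and $\tau\le\frac1{100}$, on
$I$ we have
\begin{equation}\label{rates}
-0.83\le5^k\dot\rho^{\,k}\le-0.80,\qquad
5.70\le5^k\dot\rho^{\,k+1}\le5.73 .
\end{equation}
In particular $I=[x_k,x_k']$ is bounded, and $\rho^{k+1}\ge3(k+1)^{-2}$ on $I$.

In the region $|s-k|<\frac34$ only the terms $k$ and $k+1$ of the sum defining
$V$ can be nonzero. They are supported in $|\rho^k|\le k^{-2}$ and in
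$|\rho^{k+1}|\le(k+1)^{-2}$ respectively. So on $I$ the distance from $q(x)$ to
the supports of $V_\pm$ is at least $k^{-2}/C$. By \eqref{mk} this exceeds
$C_1m(x)$, and part (c) of Theorem \ref{reduction} applies. By \eqref{U},
\[
\tfrac12\dot z^2-V_0(z)=25^{-k}\big(\tfrac12J_k^2-17\big)\qquad\text{on }I .
\]
Thus $5^k\bv$ oscillates on $I$ by at most $Ck^325^{-k}$, and $J_k^2$ by at most
$Ck^425^{-k}$. It follows that $D_k\le\frac23\tau+o(1)<\tau$ on $I$. By the
maximality of $I$, we must have $\rho^k(x_k')=3k^{-2}$. From \eqref{rates} we
obtain
\begin{equation}\label{flight}
1.2-o(1)\le\frac{x_k'-x_k}{5^kd_k}\le1.25,\qquad
6.8-o(1)\le\frac{\rho^{k+1}(x_k')}{d_k}\le7.2+o(1).
\end{equation}

\emph{Collision.} We assume that $k$ is even. The odd case is reduced to this one
by applying $R$. Choose $\bar q$ with $\rho_+(\bar q)=0$ and $z(\bar q)=1/k$, and
rescale by
\[
t=k^2\,5^{-k}(x-x_k'),\qquad Q(t)=k^2\big(q(x)-\bar q\big).
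\]
Then $Q'=5^k\dot q$. In the coordinates of Lemma \ref{collision} we have
$\rho=k^2\rho_+$ and $s-k=\zeta/(1-\zeta/k)$. At $t=0$, therefore, $\rho=3$ and
$D_{\rm in}\le\tau+o(1)$.

Let $\bar Q$ be the solution of $\bar Q''=\nabla\calV(\bar Q)$ with the same
initial data as $Q$. We follow it slightly beyond its return to $\{\rho=3\}$,
which is a bounded interval of $t$. As long as $|Q-\bar Q|\le\frac18$, we have
$-\frac32<s-k<\frac12$, and $\rho_-\ge1$ by \eqref{flight}. In this region only
the $k$-th term of the sum is present, and
\[
25^kV=\calU(s-k)+\calC(\rho,s-k).
\]
As a function of $Q$, this differs from $\calV$ by $O(1/k)$ in $C^1$. Part (b) of
Theorem \ref{reduction} and \eqref{mk} then give
\[
\int_0^t\big|Q''-\nabla\calV(Q)\big|
\le C\Big(\sqrt\mu+\frac1k\Big)(t+1)=o(1).
\]
By Gronwall's inequality, $|Q-\bar Q|+|Q'-\bar Q'|=o(1)$ on the whole interval.

Since $\bar Q$ returns transversally, $Q$ also returns to $\{\rho=3\}$, at a time
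at most $t_*+1$. Let $x_{k-1}$ be the corresponding value of $x$. Then
$\rho^k(x_{k-1})=3k^{-2}$, and Lemma \ref{collision} gives
\[
D_{k-1}(x_{k-1})=D_{\rm out}+o(1)\le\tfrac12\tau+o(1)\le\tfrac23\tau .
\]
The collision lasts $x_{k-1}-x_k'\le Ck^{-2}5^k$, and during it
$\rho^{k-1}=\rho^{k+1}$ changes by at most $Ck^{-2}$. With \eqref{flight} we
conclude that, for large $K$,
\begin{equation}\label{growth}
5^kd_k\le x_{k-1}-x_k\le\tfrac32\,5^kd_k,\qquad 6d_k\le d_{k-1}\le8d_k .
\end{equation}
This proves \eqref{ind} for $k-1$ and completes the induction. We now fix $K$.

\smallskip
\emph{Step 3: the limit of the layers.}
Put $T_k=5^kd_k$. By \eqref{growth} we have $\frac65\le T_{k-1}/T_k\le\frac85$
and $T_{K+1}\le x_K\le9T_{K+1}$. Also $T_{K+1}\ge6^{N-K-1}$. Hence
$\eps_N:=1/x_K$ tends to zero as $N\to\infty$, and for $K<k\le N$
\begin{equation}\label{scales}
\tfrac19\big(\tfrac58\big)^{k-K-1}\le\eps_NT_k\le\big(\tfrac56\big)^{k-K-1},
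\qquad \eps_Nx_k\le9\big(\tfrac56\big)^{k-K}.
\end{equation}
The functions $X\mapsto\eps_Nq_i(X/\eps_N)$ are $1$-Lipschitz on $\rr$, and their
values at $0$ tend to $0$. After passing to a subsequence, they converge locally
uniformly to functions $f_i$, and $\eps_Nx_k\to X_k$ for every $k\ge K$. By
\eqref{growth} and \eqref{scales},
\[
1=X_K>X_{K+1}>\dots\to0 .
\]

Since $0<z<1$ on $[0,x_K]$, we have $f_2=f_3$ on $[0,1]$. For fixed $k$ we have
$\eps_N(x_{k-1}-x_k')\to0$. By \eqref{ind} and \eqref{rates}, on $[X_k,X_{k-1}]$
the limit of $\eps_N\rho^{k+1}$ increases strictly from $0$, and the limit of
$\eps_N\rho^k$ decreases strictly to $0$. Recall that $\rho^{k+1}=\rho_-$ when
$k$ is even. We conclude that the graphs of $f_-=f_1$, $f_0=f_2=f_3$ and
$f_+=f_4$ over $[0,1]$ form a collapsing network.

\smallskip
\emph{Step 4: the limit interface.}
The functions $u_{\eps_N}(X,Y)=u(X/\eps_N,Y/\eps_N)$ solve \eqref{ac} in $\rr^2$.
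By part (a) of Theorem \ref{reduction} and \eqref{trace},
\[
\int_\rr\Big(\tfrac12|\nabla u|^2+W(u)\Big)dy\le C\qquad\text{for every }x .
\]
Hence \eqref{bound} holds on every bounded set, and we may assume that the energy
densities converge. We may also assume that $K$ was chosen so large that
$|w|\le\frac1{20}$. Let $G$ be the union of the graphs of $f_1,\dots,f_4$ over
$\rr$. It remains to show that $\calS=G$.

Take a closed disc disjoint from $G$. For large $N$, on the corresponding disc in
the variables $(x,y)$, each $u_i$ is within $\frac1{10}$ of
$\sign(Y-f_i(X))=\pm1$. In particular $|u_2|>g(1)$, so $P$ vanishes near the
values of $u$ and $\Delta u_i=F'(u_i)$. The function $\psi=(u_i\mp1)^2$ then
satisfies $\Delta\psi\ge2\psi$. The maximum principle and interior estimates show
that $u_i\mp1$ and its gradient are exponentially small in $1/\eps_N$ on any
smaller concentric disc. Thus $\calS\subset G$, and off $G$ the solutions
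converge locally uniformly to the map \eqref{sign}.

Conversely, if $|y-q_i(x)|\le1$, then $|u_i|\le0.7$, and so $W(u)\ge1/C$.
Therefore the limit of $W(u_{\eps_N})/\eps_N$ gives mass at least $r/C$ to every
disc of radius $r$ centered on $G$. Hence $G\subset\calS$.

So $\calS=G$, which agrees with a collapsing network in $[0,1]\times\rr$. By
Proposition \ref{coloring}, the limit of the solutions colors its regions with
$c_1,\dots,c_4$. \qed

\begin{rem}
By \cite{Be}, the weighted set $\calS$ is stationary, so the limit is a varifold
of the kind found by Allard and Almgren. Our construction uses four components,
and a potential that is smooth but not real analytic. We do not know whether
singularities of infinite type occur for real analytic potentials, for $d=2$ or
$d=3$, or in limits of stable solutions.
\end{rem}

\end{document}
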